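\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Ealg}{E_{\rm alg}}
\newcommand{\Eperc}{E_{\rm perc}}
\newcommand{\Egs}{E_{\rm gs}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Percolation and energy barriers in spherical $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the physics of spherical spin glasses the threshold energy plays two roles. It is the level at which efficient algorithms get stuck. It is also the level at which the sublevel sets stop percolating, and so it sets the barrier between deep minima. We prove that the two levels differ in general. There are two-term mixtures, arbitrarily close to pure models, in which the ground state and all other deep minima lie in one connected component of a sublevel set strictly deeper than the algorithmic threshold. For every mixture, however, the percolation threshold lies between the algorithmic threshold and a universal multiple of it. There are also mixtures whose ground states are still isolated at an arbitrarily small fraction of the algorithmic threshold. For the pure $p$-spin model with large $p$ we construct macroscopic paths beyond the threshold. We also determine its barrier height, and the low temperature exponent of its spectral gap, up to an additive constant independent of $p$.
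\end{abstract}

\maketitle

\section{Introduction}

For $p\geq2$ and $\boldsymbol{\sigma}$ on the sphere of radius $\sqrt N$ in $\mathbb R^N$, let
\[
H_{N,p}(\boldsymbol{\sigma})=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^N J_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\]
where all the couplings are independent standard Gaussian variables. This is the \emph{pure} $p$-spin model. A \emph{mixture} is a non-zero polynomial $\xi(r)=\sum_{p\geq2}\xi_pr^p$ with $\xi_p\geq0$, and the corresponding \emph{mixed} model is $H_N=\sum_p\sqrt{\xi_p}H_{N,p}$. We study the connected components of the sublevel sets
\[
\mathcal L_N(E)=\{\boldsymbol{\sigma}:\,H_N(\boldsymbol{\sigma})\leq-NE\}.
\]
Distances are measured in units of $\sqrt N$, and $B(z,r)$ is the set of points of the sphere within Euclidean distance $r$ of $z$. The limit $\Egs=-\lim_N\min H_N/N$ exists \cite{CS,JT}. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $N\to\infty$, with all other parameters fixed.

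The critical points of the pure model with $p\geq3$ were counted in expectation by Auffinger, Ben Arous and \v Cern\'y \cite{ABC}. Two energies stand out: the ground state energy $\Egs=E_0(p)$, which grows like $\sqrt{\log p}$, and the \emph{threshold}
\[
E_\infty(p)=2\sqrt{(p-1)/p}.
\]
Local minima are found between the two. Subag \cite{S17} proved that in this range the number of critical points is concentrated around its exponentially large mean, and that most pairs of them are nearly orthogonal. See \cite{AB} for mixed models and \cite{S26} for a survey.

These counts do not say how the minima are joined to one another, and this is what governs the dynamics at low temperature. How high must a path climb in order to pass from one deep minimum to another? The customary answer is: up to the threshold. In the pure model the threshold is viewed as the energy at which the level sets percolate, and this is taken to explain why the dynamics does not descend past it \cite{CK,KK}. Kent-Dobias and Kurchan \cite{KK} point out that for more complicated landscapes the notion has never been made unambiguous.

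The algorithmic half of the picture is now well understood. Let
\[
\Ealg=\int_0^1\sqrt{\xi''(t)}\,dt,
\]
which equals $E_\infty(p)$ in the pure case. Subag \cite{S21} gave a polynomial time algorithm that reaches this energy. Huang and Sellke \cite{HS1,HS2} proved that no algorithm with a Lipschitz dependence on the couplings goes further. For the geometric half, define the \emph{percolation threshold} $\Eperc$ as the supremum of all $E$ such that, for every $k$, w.h.p.\ some connected component of $\mathcal L_N(E)$ contains $k$ pairwise orthogonal points. The picture above suggests that $\Eperc=\Ealg$, and that the barrier between ground states is $N(\Egs-\Ealg)$. Our main result shows that both statements fail in general.

\begin{thm}\label{thm:main}
There is a constant $c_0>0$ with the following property. Let $K$ be a large enough integer, let $q$ be an even integer which is large enough depending on $K$, and set
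\[
p=Kq,\qquad\gamma=c_0/K,\qquad\xi(r)=r^p+\gamma^2r^q,\qquad E_*=\sqrt{\xi(1)\log p}.
\]
Then $E_*<\Egs$, and w.h.p.\ all of $\mathcal L_N(E_*)$ lies in a single connected component of $\mathcal L_N(\Ealg+\gamma/2)$. Moreover,
\[
\Eperc\geq\Ealg+\gamma/2.
\]
\end{thm}

Thus there is a giant component, containing the ground states, which no Lipschitz algorithm can enter. The margin $\gamma/2$ is small, but it does not depend on $q$. The conclusion also applies to another common candidate for the threshold, the energy $[\xi(\xi''-\xi')+\xi'^2]/(\xi'\sqrt{\xi''})$ of \cite{AB}, where all functions are evaluated at $1$. For our mixtures that energy is $E_\infty(p)+O(\gamma^2)$, while $\Ealg\geq E_\infty(p)$.

The two thresholds are nevertheless always comparable, although $\Egs/\Ealg$ is unbounded.

\begin{thm}\label{thm:universal}
There is a constant $C$ such that for every mixture
\[
\Ealg\leq\Eperc\leq C\Ealg.
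\]
In fact, w.h.p.\ every connected component of $\mathcal L_N(C\Ealg)$ has diameter less than $1$.
\end{thm}

No lower bound of this kind holds for the level at which the ground states join the giant component. The barrier around them can be much larger than the threshold suggests.

\begin{thm}\label{thm:isolated}
For every $\epsilon>0$ there is a mixture for which, w.h.p., each connected component of $\mathcal L_N(\epsilon\Ealg)$ that contains a global minimum has diameter at most $\epsilon$.
\end{thm}

The main ingredient in Theorem \ref{thm:main} concerns the pure model. It states that long paths between prescribed regions survive beyond the threshold.

\begin{thm}\label{thm:paths}
There is a constant $c_*>0$, and for each $a\in(0,1)$ a number $L_0(a)$, such that the following holds for the pure $p$-spin model. Let $z,z'$ be deterministic points at distance $d\leq1/10$, with $pd^2\geq L_0(a)$. Then w.h.p., uniformly in $z$ and $z'$, the set
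\[
\mathcal L_N\Big(E_\infty(p)+\frac{c_*}{pd^2}\Big)\cap B(z,3d)
\]
contains a path from $B(z,ad)$ to $B(z',ad)$.
\end{thm}

Theorem \ref{thm:universal} also gives the size of the barrier in the pure model. Let $\mu_\beta$ be the Gibbs measure, with density proportional to $e^{-\beta H_N}$. Let ${\rm gap}_{N,\beta}=\inf_\varphi\int|\nabla\varphi|^2d\mu_\beta/\Var_{\mu_\beta}(\varphi)$ be the spectral gap of the Langevin dynamics.

\begin{cor}\label{cor:pure}
There is a constant $C$ such that for all large $p$ and all $\epsilon>0$ the following hold for the pure $p$-spin model.
\begin{enumerate}
\item W.h.p., any two points of $\mathcal L_N(E_\infty(p))$ at distance at least $1$ are connected in $\mathcal L_N(E_\infty(p)-\epsilon)$, and are not connected in $\mathcal L_N(C)$.
\item If $\beta$ is large enough, then w.h.p.
\[
E_0(p)-C\leq-\frac1{\beta N}\log{\rm gap}_{N,\beta}\leq E_0(p)-E_\infty(p)+\epsilon.
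\]
\end{enumerate}
\end{cor}

We do not determine $\Eperc$ exactly, except when $\Egs=\Ealg$. In particular, we leave open whether $\Eperc=E_\infty(p)$ in the pure model. If this equality holds, Theorem \ref{thm:main} shows that it is a special feature of pure models.

Earlier rigorous work on barriers uses either the location of the saddles of index one \cite{ABC}, or a band of high energy or free energy around a given point \cite{AC,BJ,GJ,EMS}. It shows that barriers are of order $N$ and that the spectral gap is exponentially small. In the physics literature, Ros, Biroli and Cammarota \cite{RBC} computed the complexity of the saddles close to a given minimum, and found such saddles beyond the threshold. For the binary perceptron, Abbe, Li and Sly \cite{ALS} constructed rare clusters of solutions with linear diameter. We are not aware of earlier rigorous comparisons between $\Eperc$ and $\Ealg$. The sources of the techniques we use are given in Section \ref{sec:outline}.

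Section \ref{sec:notation} fixes notation. Section \ref{sec:outline} describes the argument and states the auxiliary results. Theorem \ref{thm:paths} is proved in Section \ref{sec:paths}, Theorem \ref{thm:main} in Section \ref{sec:main}, Theorems \ref{thm:universal} and \ref{thm:isolated} in Section \ref{sec:upper}, and Corollary \ref{cor:pure} in Section \ref{sec:pure}.

\section{Notation}\label{sec:notation}

We work on the unit sphere $\Sp$ and the closed unit ball $\Ball$ of $\mathbb R^N$, with the fields
\[
F(x)=-\frac1NH_N(\sqrt Nx),\qquad f_p(x)=-\frac1NH_{N,p}(\sqrt Nx).
\]
Thus $\mathcal L_N(E)$ becomes $\{F\geq E\}\subset\Sp$. This set is semialgebraic, so its components are path connected. We have $F(x)=\langle J,\phi(x)\rangle$, where $J$ is the standard Gaussian vector of all couplings and
\[
\langle\phi(x),\phi(y)\rangle=\E F(x)F(y)=\xi(x\cdot y)/N.
\]
The symbols $\nabla F$, $\nabla^2F$ and $\partial_vF$ denote Euclidean derivatives. The uniform probability measure on $\Sp$ is $\nu$, and $\nu(r)$ stands for $\nu(B(z,r))$. We use the elementary bounds
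\begin{equation}\label{eq:caps}
\nu(r)\geq(r/4)^N\quad(r\leq2),\qquad\qquad\nu(r)/\nu(R)\leq(2r/R)^{N-1}\quad(r\leq R\leq1).
\end{equation}
A GOE matrix on a subspace of $\mathbb R^N$ has off-diagonal entries of variance $1/N$ and diagonal entries of variance $2/N$. The letters $c$ and $C$ denote positive universal constants whose values may change. We abbreviate $E_\infty=E_\infty(p)$, and note that for the pure model
\begin{equation}\label{eq:purealg}
\int_{t^2}^1\sqrt{\xi''}=E_\infty(1-t^p).
\end{equation}

If $\Psi$ is an $s$-Lipschitz function of $J$, Gaussian concentration gives
\begin{equation}\label{eq:conc}
\P\{\pm(\Psi-\E\Psi)\geq t\}\leq e^{-t^2/2s^2}.
\end{equation}
This applies with $s^2=\xi(1)/N$ to $\sup_{\mathcal C}\inf_{\mathcal C}F$, where $\mathcal C$ ranges over any deterministic family of subsets of $\Sp$.

\section{Outline of proofs and auxiliary results}\label{sec:outline}

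The algorithm of \cite{S21} moves from a point of the ball to the sphere in small orthogonal steps, along directions in which the Hessian is large. There are so many such directions that the steps can be taken continuously along a whole path. This gives the following lemma, proved in Section \ref{sec:lift}. Its second part is essentially contained in \cite{S21}.

\begin{lem}\label{lem:lift}
For any mixture, $\epsilon>0$ and $k\geq1$, the following hold w.h.p.
\begin{enumerate}
\item For every path $m:[0,1]\to\Ball$ there is a path $x:[0,1]\to\Sp$ such that $x(s)=m(s)$ whenever $|m(s)|=1$, and for all $s$
\[
|x(s)-m(s)|\leq\sqrt{1-|m(s)|^2}+\epsilon,\qquad F(x(s))\geq F(m(s))+\int_{|m(s)|^2}^1\sqrt{\xi''}-\epsilon.
\]
\item There are $k$ orthonormal vectors, each joined to the origin by a path in $\Ball$ along which $F(m)\geq\int_0^{|m|^2}\sqrt{\xi''}-\epsilon$.
\end{enumerate}
\end{lem}

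The correlation length of $f_p$ is $p^{-1/2}$. In a ball much larger than this, the lemma connects any two points at almost exactly the threshold energy.

\begin{cor}\label{cor:lake}
Fix $z\in\Sp$ and $\rho\leq1$. W.h.p., any two points of $B(z,\rho/4)\cap\{f_p\geq E_\infty\}$ are joined by a path in $B(z,\rho)$ on which
\[
f_p\geq E_\infty-(4+\sqrt p\rho)\,e^{-p\rho^2/32}.
\]
\end{cor}

The proof of Theorem \ref{thm:paths} starts from the homogeneity of $f_p$. Projected onto the sphere, a trajectory of the algorithm is itself a path at the threshold energy. To travel a distance $d$ it passes through about $L=pd^2$ essentially independent regions of the field. We randomize the algorithm, and show that two runs are exponentially unlikely to come close to each other. This provides exponentially many separate paths. Among them we select one that ends near $z'$, and along which a small independent part of the field is large. The selection gains an energy of order $1/L$. It is carried out by a second moment computation on the exponential scale, followed by concentration, as in \cite{Fr} and \cite[Appendix IV]{S17}. Correlations between separated paths are controlled by hypercontractivity.

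We turn to the mixture of Theorem \ref{thm:main}, for which $F=f_p+\gamma f_q$. Put $\ell=q^{-1/2}$. Since the square root is subadditive,
\begin{equation}\label{eq:algmix}
\Ealg\leq E_\infty+\gamma E_\infty(q)\leq E_\infty+2\gamma.
\end{equation}
Within a distance of order $\ell$ of any fixed point there is a ball, of radius of order $\ell$, on which $f_q\geq4$. Inside such a ball Corollary \ref{cor:lake} lets us move freely, at a cost exponentially small in $K$. Between two such balls $f_q$ is of no help, but there Theorem \ref{thm:paths} gains an energy of order $1/K$ from $f_p$. The two fields can therefore take turns in keeping $F$ above $\Ealg$. The next two lemmas are proved in Section \ref{sec:route}.

\begin{lem}\label{lem:route}
There are constants $A\geq1$ and $c_0>0$ such that the following holds in the setting of Theorem \ref{thm:main}. Let $n\geq1$, and let $y_0,\dots,y_n\in\Sp$ be deterministic points with $|y_{i+1}-y_i|=3A\ell$. Then w.h.p.\ there is a path from $B(y_0,2A\ell)$ to $B(y_n,2A\ell)$, inside $\bigcup_iB(y_i,16A\ell)$, on which $F\geq E_\infty+3\gamma$.
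\end{lem}

Using many separated routes at once makes the probability of failure very small.

\begin{lem}\label{lem:cross}
In the same setting, let $1000A\leq D\leq1/\ell$. For large $N$ and all $u,u'\in\Sp$, the probability that $\{F\geq E_\infty+5\gamma/2\}$ contains no path from $B(u,D\ell)$ to $B(u',D\ell)$ is at most
\[
\exp\big(-N\gamma^2e^{D^2/32}/128\big).
\]
\end{lem}

This bound is strong enough to be applied to all pairs of deep points together. We do so by a first moment computation with two planted points, in the spirit of \cite{ACO}.

The upper bounds use a device from dependent percolation \cite{Sz,Ra}: a connected set contains a well separated binary tree of points, and there are few such trees. For a mixture $\xi$ and $j\geq0$, put
\[
s_j^2=\sum_{64^j\leq p<64^{j+1}}\xi_p.
\]
The following lemma is proved in Section \ref{sec:upper}.

\begin{lem}\label{lem:tree}
Let $i\geq0$ and suppose that $s_j=0$ for $j<i$. W.h.p., every connected subset of $\Sp$ of diameter at least $8^{-i}$ contains a point at which
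\[
F\leq C\sum_{j\geq i}s_j\sqrt{1+i2^{i-j}}.
\]
\end{lem}

\subsection*{Results on the pure model}

We use the following facts from \cite{ABC} and \cite[Corollaries 2 and 8, Appendix IV]{S17}.

\begin{thm}\label{thm:known}
Let $p\geq3$. Then $\max_\Sp f_p\to E_0(p)$ almost surely and in mean, where $E_0(p)>E_\infty$ solves
\[
\frac12+\frac12\log(p-1)-\frac{E^2}2+\int_{-2}^2\log\Big(\sqrt{\tfrac p{p-1}}\,E-t\Big)\frac{\sqrt{4-t^2}}{2\pi}\,dt=0.
\]
For $E\in(E_\infty,E_0(p))$, the mean number of critical points with $f_p>E$ is exponentially large, and their number divided by its mean tends to $1$ in probability. For any $\epsilon>0$, the mean number of pairs of such points with $\epsilon\leq|x\cdot y|<1$ is exponentially smaller than the square of that mean.
\end{thm}

The equation gives
\begin{equation}\label{eq:E0}
E_0(p)^2=\log p+\log\log p+O(1).
\end{equation}
By the second part of the theorem, $k$ of these critical points chosen uniformly at random have w.h.p.\ all their overlaps in $(-\epsilon,\epsilon)$. We orthonormalize them, use the gradient bound of Lemma \ref{lem:hess}, and let $\epsilon\to0$ and $E\to E_0(p)$. Together with \eqref{eq:conc}, this shows that for every $k$
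\begin{equation}\label{eq:frames}
\lim_{N\to\infty}\E\max\Big\{\frac1k\sum_{i\leq k}f_p(x_i):\ x_1,\dots,x_k\text{ orthonormal}\Big\}=E_0(p).
\end{equation}

\section{Proofs of Lemma \ref{lem:lift} and Corollary \ref{cor:lake}}\label{sec:lift}

\subsection{Proof of Lemma \ref{lem:lift}}

It is enough to prove the lemma with $C\epsilon$ in place of $\epsilon$. We work on the event of Lemma \ref{lem:hess}, with its constants $\kappa$ and $\Lambda$. Fix a large integer $n$ and then a small $\tau>0$, both independent of $N$.

Let $\Delta(s)=(1-|m(s)|^2)/n$ and $m_0=m$. For $j<n$ we set $m_{j+1}=m_j+\sqrt\Delta\,v_j$, where $v_j(s)$ is a continuous unit vector field such that, for all $s$,
\begin{gather}
|v_j\cdot y|\leq\tau\quad\text{for }y\in\{m,v_0,\dots,v_{j-1},\nabla F(m_j)\},\label{eq:orth}\\
\nabla^2F(m_j)[v_j,v_j]\geq2\sqrt{\xi''(|m_j|^2)}-2\epsilon.\label{eq:large}
\end{gather}
To construct $v_j$, note that for each $s$ there is a subspace $Y_s$, of dimension at least $\kappa N-n-2\geq3$, whose unit vectors satisfy \eqref{eq:orth} with $0$ in place of $\tau$ and \eqref{eq:large} with $\epsilon$ in place of $2\epsilon$. Take a partition $(t_i)$ of $[0,1]$. Choose unit vectors $e_i\in Y_{t_i}$ one after another, with $e_{i+1}$ orthogonal to both $e_i$ and $\nabla^2F(m_j(t_i))e_i$. On $[t_i,t_{i+1}]$, let $v_j$ run along the quarter circle from $e_i$ to $e_{i+1}$. The quadratic form $\nabla^2F(m_j(t_i))$ has no cross term on this circle. By uniform continuity, \eqref{eq:orth} and \eqref{eq:large} therefore hold for all $s$ once the partition is fine enough. The partition may depend on $N$, $F$ and $m$.

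From \eqref{eq:orth},
\[
|m_j|^2=|m|^2+j\Delta+O(n\tau),\qquad|m_n-m|^2=1-|m|^2+O(n\tau).
\]
By Taylor's formula,
\[
F(m_{j+1})-F(m_j)\geq-\tau+\Delta\Big(\sqrt{\xi''(|m_j|^2)}-\epsilon\Big)-\Lambda\Delta^{3/2}.
\]
Summing over $j$ gives a Riemann sum for $\int_{|m|^2}^1\sqrt{\xi''}$. Hence $x=m_n/|m_n|$ satisfies part (1), if $n$ is large and $\tau$ is small. Where $|m|=1$ we have $\Delta=0$, so $x=m$ there.

For part (2), perform the same steps $k$ times from the single point $m=0$. Take $\tau=0$, and choose each $v_j$ orthogonal to all vectors used before, of which there are at most $kn$. The polygonal lines through the points $m_j$ have the required properties. \qed

\subsection{Proof of Corollary \ref{cor:lake}}

Let $t^2=1-\rho^2/16$, so that $t^p\leq e^{-p\rho^2/32}$. Given the two points $y$ and $y'$, let $m$ run radially from $y$ to $ty$, then along the geodesic from $y$ to $y'$ scaled by $t$, and then radially to $y'$. By \eqref{eq:purealg}, the lower bound of Lemma \ref{lem:lift} is
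\[
E_\infty+|m|^p\big(f_p(m/|m|)-E_\infty\big)-\epsilon.
\]
On the radial segments this is at least $E_\infty-\epsilon$. By Lemma \ref{lem:modulus} and \eqref{eq:conc}, w.h.p.\ $f_p\geq-1-\sqrt p\rho$ on $B(z,\rho/4)$. So on the middle segment the bound is at least $E_\infty-t^p(3+\sqrt p\rho)-\epsilon$. The lifted path stays within distance $\rho/4+(1-t)+\rho/4+\epsilon$ of $z$. It remains to take $\epsilon$ small. \qed

\section{Proof of Theorem \ref{thm:paths}}\label{sec:paths}

Set $L=\lceil pd^2\rceil$ and $\epsilon=L^{-2}$. Throughout the section $L$ is assumed to be large, depending only on $a$. Define $\eta\in(0,\pi/2)$ by $\sin^2\eta=\epsilon/p$, and let $k$ be the smallest integer with $\cos^k\eta\leq z\cdot z'=1-d^2/2$. Then
\begin{equation}\label{eq:param}
e^{-\epsilon}\leq\cos^p\eta\leq e^{-\epsilon/2},\qquad L^3/4\leq k\leq3L^3,\qquad\eta\leq ad/20.
\end{equation}
For fixed $p$ the pair $(L,k)$ takes finitely many values. All estimates below are therefore uniform in $z$ and $z'$.

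We write $f_p=\sqrt{1-s}\,g+\sqrt s\,h$, where $g$ and $h$ are independent copies of $f_p$, and $s$ is chosen below. The field $g$ is used to build paths and $h$ to select among them.

\subsection{A random path at the threshold energy}

To an orthonormal frame $\omega=(x_0,v_0,\dots,v_{k-1})$ we associate the points
\[
x_{i+1}=\cos\eta\,x_i+\sin\eta\,v_i,\qquad\text{which satisfy}\qquad x_i\cdot x_j=\cos^{|i-j|}\eta.
\]
Let $\Gamma(\omega)$ be the union of the geodesic arcs $[x_i,x_{i+1}]$ with $i_0\leq i<k$, where $i_0=\lceil2\epsilon^{-1}\log(1/\epsilon)\rceil$. Let $U$ be the law under which $x_0$ is uniform in $B(z,ad/4)$ and, given $x_0$, the rest of the frame is uniform. We have $|x_{i_0}-x_0|^2\leq C(\log L)/p$ and $d\leq|x_k-x_0|\leq d+\eta$. Hence $\Gamma(\omega)$ starts in $B(z,ad)$ and is contained in $B(z,3d)$.

Let $\mathcal A=\{\omega:x_k\in B(z',ad)\}$. Given $x_0$, the point $x_k$ is uniform on a subsphere of radius at most $2d$, which passes within distance $ad/2$ of $z'$. By \eqref{eq:caps},
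\begin{equation}\label{eq:UA}
U(\mathcal A)\geq(a/16)^N.
\end{equation}

Let $V_i={\rm span}(x_0,v_0,\dots,v_{i-1})$, and let $W_i$ be the compression of $\nabla^2g(x_i)/\sqrt{p(p-1)}$ to $V_i^\perp$. Suppose for the moment that $\omega$ is deterministic. For $v\perp V_i$ and $j\geq2$ we have
\[
N\Cov\big(\partial_v^jg(x_i),g(y)\big)=\xi^{(j)}(x_i\cdot y)\,(v\cdot y)^j.
\]
Differentiate this twice in $y$ at $y=x_l$ with $l\leq i$, where $v\cdot y=0$. For $j\geq3$ we find that
\begin{equation}\label{eq:indep}
\partial_v^jg(x_i)\text{ is independent of }W_0,\dots,W_i.
\end{equation}
For $j=2$ and $v'\perp V_l$ we find that $\Cov(W_i[v,v],W_l[v',v'])=\frac2N\chi^{i-l}(v\cdot v')^2$, where $\chi=\cos^{p-2}\eta$. Therefore
\begin{equation}\label{eq:markov}
W_0=G_0,\qquad W_i=\chi\,W_{i-1}|_{V_i^\perp}+\sqrt{1-\chi^2}\,G_i,
\end{equation}
where the $G_i$ are independent GOE matrices on the spaces $V_i^\perp$.

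Now generate $\omega$ by the following \emph{procedure}. Take $x_0$ uniform in $B(z,ad/4)$. Given $V_i$, let $e$ be a top unit eigenvector of $W_i$, and take $v_i$ uniform among the unit vectors $v\in V_i^\perp$ with $(v\cdot e)^2\geq1-\epsilon$. Let $w_i$ be the density of $v_i$ with respect to the uniform law on the unit sphere of $V_i^\perp$. For large $N$ we have $w_i\leq\epsilon^{-N}$. Put $w_{<j}=\prod_{i<j}w_i$ and $w=w_{<k}$. Given $g$, the law of $\omega$ is $w\,dU$. For fixed $\omega$, the weight $w_{<j}$ is a function of $G_0,\dots,G_{j-1}$.

Let $\mathcal G(\omega)$ be the event that $g\geq E_\infty-9\epsilon$ on $\Gamma(\omega)$.

\begin{lem}\label{lem:good}
For large $N$, every $\omega$ and every $j\leq k$,
\[
\E\,w_{<j}(\omega)=1\qquad\text{and}\qquad\E\big[w(\omega)\mathbf 1_{\mathcal G(\omega)}\big]\geq2^{-k-1}.
\]
\end{lem}

\begin{proof}
The weights and the event $\mathcal G$ are unchanged when $\omega$ and $g$ are rotated together. So neither expectation depends on $\omega$, and we may integrate them against $U$. This proves the first claim. It also shows that the second expectation is the probability of $\mathcal G$ under the procedure.

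Under the procedure, given $V_i$, the earlier vectors and $G_0,\dots,G_{i-1}$, the matrix $G_i$ is still a GOE matrix on $V_i^\perp$. By adding independent entries, we extend the $G_i$ to independent GOE matrices on $\mathbb R^N$. By \eqref{eq:markov}, each $W_i$ is then the compression of a GOE matrix to a subspace of codimension $i+1$. By interlacing, its norm and its top eigenvalue both tend to $2$ in probability. Hence w.h.p.\ $W_i[v_i,v_i]\geq2-5\epsilon$ for all $i$.

By \eqref{eq:indep}, the variables $\partial_{v_i}^jg(x_i)$ with $j\geq3$ are centered Gaussian with variance $O(1/N)$ under the procedure. So is $g(x_0)$. Given $g$ and the earlier vectors, the law of $v_i$ is symmetric. Thus, with probability at least $2^{-k}$, we have $\partial_{v_i}g(x_i)\geq0$ for all $i$.

Recall that $\sqrt{p(p-1)}=pE_\infty/2$. By homogeneity, with probability at least $2^{-k}-o(1)$, for all $i$ and all $\theta\in[0,\eta]$,
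\begin{align*}
g(\cos\theta\,x_i+\sin\theta\,v_i)&=\sum_{j=0}^p\frac{\cos^{p-j}\theta\,\sin^j\theta}{j!}\,\partial_{v_i}^jg(x_i)\\
&\geq\cos^p\theta\;g(x_i)+\Big(1-\frac{5\epsilon}2\Big)E_\infty\cos^{p-2}\theta\cdot\frac p2\sin^2\theta-o(1)\\
&\geq\cos^p\theta\;g(x_i)+(1-3\epsilon)E_\infty(1-\cos^p\theta)-o(1).
\end{align*}
The last line uses $\cos^{p-2}\theta\geq1-\epsilon/2$ and $\frac p2\sin^2\theta\geq1-\cos^p\theta$. By induction, on the arc $[x_i,x_{i+1}]$ we have
\[
g\geq(1-3\epsilon)E_\infty(1-\cos^{pi}\eta)-o(1).
\]
For $i\geq i_0$ we have $\cos^{pi}\eta\leq\epsilon$. Since $E_\infty<2$, the lemma follows.
\end{proof}

\subsection{Selection by the independent field}

For fixed $\omega$, let $\Sigma=\sum_{i=0}^kh(x_i)$ and $X=\Sigma/\sqrt{\Var\Sigma}$. A point $x$ of the arc $[x_i,x_{i+1}]$ satisfies $x\cdot x_j\geq\cos^{|i-j|+1}\eta$. By \eqref{eq:param},
\[
N\Cov(h(x),\Sigma)\geq c/\epsilon,\qquad1\leq N\Var\Sigma\leq Ck/\epsilon\leq CL/\epsilon^2.
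\]
Hence $\Cov(h(x),X)\geq3c_1/\sqrt{NL}$ on $\Gamma(\omega)$, for a universal $c_1\in(0,1)$. The process $h(x)-\Cov(h(x),X)X$ is independent of $X$. It tends to $0$ uniformly on $\Gamma(\omega)$, in probability, since after multiplication by $\sqrt N$ its law does not depend on $N$. Therefore the event
\[
\mathcal H(\omega)=\big\{X\geq\sqrt N,\ \ h\geq2c_1/\sqrt L\text{ on }\Gamma(\omega)\big\}
\]
has probability at least $\pi_N/2$ for large $N$, where $\pi_N=\P\{X\geq\sqrt N\}=e^{-N/2+o(N)}$.

Take $s=c_1^2/(4L)$. On $\mathcal G(\omega)\cap\mathcal H(\omega)$, everywhere on $\Gamma(\omega)$,
\begin{equation}\label{eq:level}
f_p\geq(1-s)(E_\infty-9\epsilon)+\frac{c_1^2}L\geq E_\infty+\frac{c_1^2}{2L}-\frac9{L^2}.
\end{equation}
Define
\[
Y=\int_{\mathcal A}w(\omega)\,\mathbf 1_{\mathcal G(\omega)}\mathbf 1_{\mathcal H(\omega)}\,dU(\omega).
\]
By Lemma \ref{lem:good} and the independence of $g$ and $h$,
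\begin{equation}\label{eq:first}
\E Y\geq2^{-k-2}\pi_NU(\mathcal A).
\end{equation}

\subsection{The second moment}

Define $b$ by $8b/a=e^{-2}(a/16)^2$. We say that a frame $\omega'$ \emph{meets $\omega$ at step $j$} if $|x_j'-x_i|\leq bd$ for some $i$.

We first show that separated frames see almost independent parts of the fields. Let $x,y\in B(z,3d)$ with $|x-y|\geq bd$, and put $r=x\cdot y$. Then $r>0$ and $p(1-r)\geq b^2L/4$. Let $\mathbf A,\mathbf B$ be symmetric matrices of unit Hilbert--Schmidt norm with $\mathbf Ax=\mathbf By=0$. Differentiating the covariance of $g$ gives
\[
N\Cov\big(\langle\mathbf A,\nabla^2g(x)\rangle,\langle\mathbf B,\nabla^2g(y)\rangle\big)=2\xi''(r)\,{\rm tr}(\mathbf{AB})+4\xi'''(r)\,\mathbf Ay\cdot\mathbf Bx+\xi''''(r)\,\mathbf A[y,y]\,\mathbf B[x,x].
\]
Here $|\mathbf Ay|^2$ and $|\mathbf A[y,y]|$ are at most $1-r^2$, and the same holds for $\mathbf B$ and $x$. Each of the two variables has variance $2p(p-1)/N$. So their correlation is at most
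\[
C\big(1+p(1-r)\big)^2r^{p-4}\leq Ce^{-b^2L/8}
\]
in absolute value. The correlation $r^p$ of $h(x)$ and $h(y)$ obeys the same bound.

Suppose that $\omega'$ never meets $\omega$. After normalizing the entries, $(G_0,\dots,G_{k-1},X)$ and $(G_0',\dots,G_{k-1}',X')$ are standard Gaussian vectors. By \eqref{eq:markov} and the bound $1-\chi^2\geq\epsilon/2$, their cross-covariance has operator norm at most
\[
\varrho=C(k/\epsilon+k^2)e^{-b^2L/8}\leq CL^6e^{-b^2L/8}.
\]
Set $\delta=2\varrho\,(k\log(1/\epsilon)+1)$, so that $\delta\leq e^{-b^2L/16}$. We have $w\leq\epsilon^{-kN}$ and $\pi_N\geq e^{-N}$. Lemma \ref{lem:hyper} therefore gives
\begin{equation}\label{eq:apart}
\E\big[w(\omega)\mathbf 1_{\{X\geq\sqrt N\}}\;w(\omega')\mathbf 1_{\{X'\geq\sqrt N\}}\big]\leq e^{\delta N}\pi_N^2.
\end{equation}
So the pairs that never meet contribute at most $e^{\delta N}\pi_N^2U(\mathcal A)^2$ to $\E Y^2$.

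Now consider the pairs for which $\omega'$ first meets $\omega$ at step $j$. We drop the restriction to $\mathcal A$ and the indicators of $\mathcal G$ and $\mathcal H$. We then integrate out $v_j',\dots,v_{k-1}'$, which replaces $w(\omega')$ by $w_{<j}(\omega')$. This weight involves only the Hessians at $x_0',\dots,x_{j-1}'$, and these points are separated from $\omega$. As in \eqref{eq:apart}, we get $\E[w(\omega)w_{<j}(\omega')]\leq e^{\delta N}$.

Under $U$, the transition from $x_0'$ to $x_j'$ preserves $\nu$. So the density of $x_j'$ is at most $1/\nu(ad/4)$. By \eqref{eq:caps}, the pairs that meet contribute at most
\[
e^{\delta N}(k+1)^2\,\frac{\nu(bd)}{\nu(ad/4)}\leq e^{\delta N}(k+1)^2(8b/a)^{N-1}.
\]
By \eqref{eq:UA} and the choice of $b$, this is at most $e^{\delta N}\pi_N^2U(\mathcal A)^2$ for large $N$. Together with \eqref{eq:first} we obtain, for large $N$,
\[
\P\{Y>0\}\geq(\E Y)^2/\E Y^2\geq e^{-2\delta N}.
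\]

Let $\Psi$ be the supremum of $\min f_p$ over all paths in $B(z,3d)$ from $B(z,ad)$ to $B(z',ad)$. When $Y>0$, $\Psi$ is at least the right-hand side of \eqref{eq:level}. By \eqref{eq:conc}, $\E\Psi$ is smaller than that value by at most $2\sqrt\delta$. By \eqref{eq:conc} again, w.h.p.
\[
\Psi\geq E_\infty+\frac{c_1^2}{2L}-\frac9{L^2}-3e^{-b^2L/32}>E_\infty+\frac{c_1^2}{8pd^2}.
\]
This proves the theorem with $c_*=c_1^2/8$. \qed

\section{Proofs of Lemmas \ref{lem:route} and \ref{lem:cross}}\label{sec:route}

\subsection{Proof of Lemma \ref{lem:route}}

By \eqref{eq:caps}, for large $q$ the ball $B(y_i,A\ell)$ contains at least $(A/2)^{N-1}$ points at mutual distances at least $\ell$. For any two of them, $\E(f_q(x)-f_q(y))^2\geq c/N$. Sudakov's minoration \cite{LT} gives
\[
\E\max_{B(y_i,A\ell)}f_q\geq c\sqrt{\log(A/2)}.
\]
Fix $A$ so that the right-hand side is at least $6$, and let $z_i$ be the maximizer. By Lemma \ref{lem:modulus} and \eqref{eq:conc}, there is a constant $\alpha\in(0,1)$ such that w.h.p., for all $i$,
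\begin{equation}\label{eq:lakes}
f_q\geq4\ \text{ on }B(z_i,\alpha\ell),\qquad\qquad f_q\geq-17A\ \text{ on }B(y_i,16A\ell).
\end{equation}
The constants $A$ and $\alpha$ do not depend on $K$ or $q$. We set
\[
c_0=\frac{c_*}{25A^2(17A+3)}.
\]

Condition on $f_q$, which is independent of $f_p$. The distance $d_i=|z_{i+1}-z_i|$ lies in $[A\ell,5A\ell]$, so $A^2K\leq pd_i^2\leq25A^2K$. For large $K$ and $q$, Theorem \ref{thm:paths} applies with $a=\alpha/(20A)$. It gives w.h.p.\ a path from $B(z_i,\alpha\ell/4)$ to $B(z_{i+1},\alpha\ell/4)$, inside $B(y_i,16A\ell)$, on which $f_p\geq E_\infty+(17A+3)\gamma$. By \eqref{eq:lakes}, $F\geq E_\infty+3\gamma$ on this path.

The end of one such path and the start of the next both lie in $B(z_i,\alpha\ell/4)\cap\{f_p\geq E_\infty\}$. By Corollary \ref{cor:lake} they are joined in $B(z_i,\alpha\ell)$ by a path on which
\[
f_p\geq E_\infty-(4+\alpha\sqrt K)e^{-\alpha^2K/32}\geq E_\infty-\gamma,
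\]
provided that $K$ is large. By \eqref{eq:lakes}, $F\geq E_\infty+3\gamma$ on this path too. Concatenating all these paths proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:cross}}

Let $t=D\ell/4$ and $m=\lceil e^{D^2/32}\rceil$. On a great circle through $u$ and $u'$, take equally spaced points $y_0=u,y_1,\dots,y_n$ with
\[
|y_{i+1}-y_i|=3A\ell/\sqrt{1-t^2},\qquad|y_n-u'|\leq4A\ell,\qquad1\leq n\leq C/\ell.
\]
Let $e_1,\dots,e_m$ be orthonormal vectors orthogonal to the plane of the circle, and put
\[
y_i^j=\sqrt{1-t^2}\,y_i+te_j,\qquad T_j=\bigcup_iB(y_i^j,16A\ell).
\]
Let $\Psi_j$ be the supremum of $\min F$ over all paths in $T_j$ from $B(y_0^j,2A\ell)$ to $B(y_n^j,2A\ell)$. These two balls are contained in $B(u,D\ell)$ and $B(u',D\ell)$, respectively. By Lemma \ref{lem:route} and \eqref{eq:conc}, $\E\Psi_j\geq E_\infty+11\gamma/4$ for large $N$. This is uniform in $u$ and $u'$, because the law of $\Psi_j$ depends only on $n$.

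If $x\in T_j$ and $x'\in T_{j'}$ with $j\neq j'$, then $|x\pm x'|\geq\sqrt2\,t-32A\ell\geq t$. Hence
\[
\xi(x\cdot x')\leq2(1-t^2/2)^q\leq2e^{-D^2/32}.
\]
As a function of $J$, the average $\bar\Psi=\frac1m\sum_j\Psi_j$ is therefore Lipschitz, with squared constant at most
\[
\sup_{x_j\in T_j,\ \pm}\Big|\frac1m\sum_{j\leq m}\pm\phi(x_j)\Big|^2\leq\frac1N\Big(\frac2m+2e^{-D^2/32}\Big)\leq\frac4Ne^{-D^2/32}.
\]
If there is no path as in the lemma, then $\bar\Psi\leq E_\infty+5\gamma/2\leq\E\bar\Psi-\gamma/4$. The bound follows from \eqref{eq:conc}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Call a point $x\in\Sp$ \emph{deep} if $F(x)\geq E_*$. Call two points \emph{connected} if they lie in the same component of $\{F\geq E_\infty+5\gamma/2\}$. By \eqref{eq:algmix}, it is enough to show that w.h.p.\ all deep points are connected, and that there are arbitrarily many pairwise orthogonal ones.

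\subsection{Existence of deep points}

Since $p$ and $q$ are even, $\xi(r)\leq\xi(1)r^q$ on $[-1,1]$. For orthonormal $n$-tuples $(x_i)$ and $(x_i')$, it follows that
\[
\E\Big(\sum_iF(x_i)-\sum_iF(x_i')\Big)^2=\frac2N\Big(n\xi(1)-\sum_{i,j}\xi(x_i\cdot x_j')\Big)\geq\xi(1)\,\E\Big(\sum_if_q(x_i)-\sum_if_q(x_i')\Big)^2.
\]
By the Sudakov--Fernique inequality, \eqref{eq:frames} and \eqref{eq:conc}, w.h.p.\ there is an orthonormal $n$-tuple on which the average of $F$ is at least $\sqrt{\xi(1)}E_0(q)-o(1)$. By \eqref{eq:E0}, $E_0(q)^2>\log p$ once $q$ is large in terms of $K$. In particular, $\Egs>E_*$. W.h.p.\ $F\leq\Egs+1$ everywhere, so a positive fraction of the $n$ points are deep, and this fraction does not depend on $n$. Thus, for every $k$, w.h.p.\ there are $k$ pairwise orthogonal deep points.

\subsection{Two planted points}

Let $\beta=E_*/\xi(1)$, so that $\beta^2\xi(1)=\beta E_*=\log p$. For $u,u'\in\Sp$ define
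\[
F^{u,u'}(x)=F(x)+\beta\xi(u\cdot x)+\beta\xi(u'\cdot x),
\]
and note that $F^{u,u'}\geq F$. Choose $D$ so that $e^{D^2}=(\log p)^{1/4}$. For large $q$ it satisfies the assumption of Lemma \ref{lem:cross}.

For $x\in B(u,D\ell)$,
\[
\beta\xi(u\cdot x)\geq\beta\gamma^2e^{-D^2}\geq c\gamma^2(\log p)^{1/4}.
\]
On the other hand, by Lemma \ref{lem:modulus} the maximum of $-F$ on this ball has mean at most $2\sqrt KD$. For large $q$, \eqref{eq:conc} then shows that $F^{u,u'}\geq3$ on all of $B(u,D\ell)\cup B(u',D\ell)$, except with probability $2\exp(-cN\gamma^4\sqrt{\log p})$. Since $E_\infty+5\gamma/2\leq3$, we may combine this with Lemma \ref{lem:cross}. For large $q$ and $N$, and for all $u,u'$, we obtain
\begin{equation}\label{eq:planted}
\P\big\{u,u'\text{ are not connected for the field }F^{u,u'}\big\}\leq e^{-MN},\qquad M=(\log p)^{1/200}.
\end{equation}

\subsection{All pairs of deep points}

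Let $r_0=1/(\sqrt p\log p)$. By Lemma \ref{lem:modulus}, w.h.p.
\begin{equation}\label{eq:osc}
|F(x)-F(y)|\leq C/\sqrt{\log p}\qquad\text{whenever }|x-y|\leq r_0.
\end{equation}
With the same constant $C$, put $E'=E_*-C/\sqrt{\log p}$. Then $\beta E'\geq\log p-C$. Let $\mathcal V$ be the $\nu\otimes\nu$ measure of the set of pairs $(u,u')$ that are not connected and satisfy
\[
|u\cdot u'|\leq3/4,\qquad F(u)\geq E',\qquad F(u')\geq E'.
\]

Bound the indicator of the last two conditions by $\exp(N\beta(F(u)+F(u')-2E'))$. This exponential is a constant multiple of the density that changes the law of $F$ into that of $F^{u,u'}$. For large $q$ we have $\beta^2\xi(3/4)\leq1$. So \eqref{eq:planted} gives
\[
\E\mathcal V\leq\exp\Big(N\big[\beta^2\xi(1)+\beta^2\xi(3/4)-2\beta E'-M\big]\Big)\leq\exp\big(N[-\log p-M+C]\big).
\]

Suppose that \eqref{eq:osc} holds and that two deep points $x,x'$ with $|x\cdot x'|\leq1/2$ are not connected. Then $F\geq E'\geq3$ on $B(x,r_0)$ and on $B(x',r_0)$. So every pair in the product of these balls is counted in $\mathcal V$, and by \eqref{eq:caps}
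\[
\mathcal V\geq\nu(r_0)^2\geq\exp\big(N[-\log p-2\log\log p-C]\big).
\]
For large $q$, $M$ is much larger than $\log\log p$. By Markov's inequality, w.h.p.\ any two deep points with overlap in $[-1/2,1/2]$ are connected.

Finally, take four pairwise orthogonal deep points. They are connected to one another. Every unit vector has overlap in $[-1/2,1/2]$ with at least one of them. Hence all deep points are connected. \qed

\section{Proofs of Lemma \ref{lem:tree} and Theorems \ref{thm:universal} and \ref{thm:isolated}}\label{sec:upper}

\subsection{Proof of Lemma \ref{lem:tree}}

Let $r_n=8^{-n}/10$, and let $\mathcal N_n$ be a maximal $r_n/10$-separated subset of $\Sp$. Consider the infinite binary tree, with its root placed at level $i$. Given a connected set $\mathcal C$ of diameter at least $8^{-i}$, attach a point $y_w\in\mathcal C$ to each vertex $w$ as follows. The point at the root is arbitrary. If $w$ is at level $n$, one child of $w$ receives $y_w$, and the other receives a point of $\mathcal C$ at distance exactly $r_n$ from $y_w$. Such a point exists because $\mathcal C$ is connected. Let $x_w$ be a point of $\mathcal N_n$ closest to $y_w$.

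Let $\mathcal T_n$ be the set of all arrays $(x_w)$, up to level $n$, that can arise in this way. The root has at most $e^{CN(i+1)}$ possible positions. Given its parent, any other vertex has at most $e^{CN}$. Hence
\begin{equation}\label{eq:count}
\log|\mathcal T_n|\leq CN(i+2^{n-i}).
\end{equation}
All the points lie within distance $1/4$ of the root, so their overlaps are at least $1/2$. Let $w$ be at level $l$. Below each child of $w$, all the points $x_{w'}$, and the geodesic arcs between them, lie within distance $5r_{l+1}/4$ of the point of $\mathcal C$ attached to that child. The two subtrees below $w$ are therefore at distance at least $r_l/2$ from each other.

Let $F_j$ be the part of $F$ with degrees in $[64^j,64^{j+1})$. Suppose that $x\cdot y\geq1/2$, and that $v$ and $v'$ are unit tangent vectors at $x$ and $y$. A term $r^P$ of $\xi$ contributes at most $Pr^{P-1}+P^2r^{P-2}(1-r^2)$ to the covariance of the derivatives, where $r=x\cdot y$. It follows that
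\begin{equation}\label{eq:covdecay}
\big|\Cov(F_j(x),F_j(y))\big|+64^{-j}\big|\Cov(\partial_vF_j(x),\partial_{v'}F_j(y))\big|\leq\frac{Cs_j^2}Ne^{-64^j|x-y|^2/4}.
\end{equation}

For an array in $\mathcal T_n$, let $X_{j,n}$ be the average of $F_j(x_w)$ over the $2^{n-i}$ vertices of level $n$. A given vertex of level $j$ has its last common ancestor at level $l$ with $2^{j-l-1}$ other vertices of level $j$. Since $\sum_{l<j}2^{j-l}e^{-c64^{j-l}}\leq C$, \eqref{eq:covdecay} gives
\[
\Var X_{j,j}\leq Cs_j^2\,2^{i-j}/N.
\]
For $n\geq j$, the difference $X_{j,n+1}-X_{j,n}$ is an average of integrals of derivatives of $F_j$, along arcs of length at most $2r_n$. Grouping the arcs by their ancestor at level $j$, we get in the same way
\[
\Var(X_{j,n+1}-X_{j,n})\leq Cs_j^2\,2^{i-j}\,64^{j-n}/N.
\]
By \eqref{eq:count} and the standard bound on the maximum of finitely many Gaussian variables,
\[
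\E\max_{\mathcal T_j}X_{j,j}+\sum_{n\geq j}\E\max_{\mathcal T_{n+1}}|X_{j,n+1}-X_{j,n}|\leq Cs_j\sqrt{1+i2^{i-j}}\,\sum_{n\geq j}\Big(\frac{\sqrt2}8\Big)^{n-j}.
\]
For the array built from $\mathcal C$, continuity gives $\inf_{\mathcal C}F\leq\liminf_n\sum_jX_{j,n}$. So $\E\sup_{\mathcal C}\inf_{\mathcal C}F$ is bounded as in the statement, and \eqref{eq:conc} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:universal}}

The intervals $[1-64^{-j}/2,\,1-64^{-j}/4]$ are disjoint, and on the $j$-th one $\xi''\geq c\,64^{2j}s_j^2$. Hence
\begin{equation}\label{eq:algsum}
\Ealg\geq c\sum_js_j.
\end{equation}
The upper bound and the statement on diameters now follow from Lemma \ref{lem:tree} with $i=0$.

For the lower bound, take the $k$ vectors of Lemma \ref{lem:lift}(2). Join any two of them through the origin, using the paths given there, and apply Lemma \ref{lem:lift}(1). The result is a path on $\Sp$ with the same endpoints, on which $F\geq\Ealg-2\epsilon$. \qed

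\subsection{Proof of Theorem \ref{thm:isolated}}

For a small $t>0$ and a large integer $n$, take
\[
p=64^{4n},\qquad g=n^{-1/2}\sum_{j=1}^nf_{64^j},\qquad F=f_p+tg.
\]
By \eqref{eq:algsum} and \eqref{eq:E0}, $\Ealg\geq ct\sqrt n$ and $E_0(p)\leq C\sqrt n$.

All degrees are even and at most $p$, so the Sudakov--Fernique inequality gives
\[
\E\max(f_p+2tg)\leq\sqrt{1+4t^2}\;\E\max f_p.
\]
Also $\E\max F\geq\E\max f_p$ by Jensen's inequality. Hence w.h.p.\ every maximizer $x^*$ of $F$ satisfies
\[
tg(x^*)\leq\max(f_p+2tg)-\max F\leq2t^2E_0(p)+1.
\]
Let $d=8^{-2n}$. By Lemma \ref{lem:modulus}, for large $n$, w.h.p.\ $g$ changes by at most $1$ over any distance at most $d$. By Lemma \ref{lem:tree} for $f_p$, with $i=2n$ and $j=4n$, w.h.p.\ every path of diameter at least $d$ contains a point at which $f_p\leq C$.

So every path that starts at $x^*$ and leaves $B(x^*,d)$ contains a point at which
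\[
F\leq C+2t^2E_0(p)\leq C(1+t^2\sqrt n).
\]
If $t$ is small and then $n$ is large, this is less than $\epsilon\Ealg$, and $2d\leq\epsilon$. \qed

\section{Proof of Corollary \ref{cor:pure}}\label{sec:pure}

Write $f=f_p$ and $E_0=E_0(p)$. Join two points $x,y\in\Sp$ by the two radii through the origin, and apply Lemma \ref{lem:lift}(1) and \eqref{eq:purealg}. W.h.p., for all $x$ and $y$, this gives a path from $x$ to $y$ on which
\begin{equation}\label{eq:radial}
f\geq\min\{f(x),f(y),E_\infty\}-\epsilon.
\end{equation}
Since $E_\infty<2$, Theorem \ref{thm:universal} gives a constant $C_1$ such that w.h.p.\ all components of $\{f\geq C_1\}$ have diameter less than $1$. This proves part (1).

For part (2), assume that $E_0>C_1+2$. By Lemma \ref{lem:hess} we can choose $r>0$, independent of $N$ and $\beta$, such that w.h.p.\ $f$ oscillates by at most $\epsilon$ on every ball of radius $3r$. Cover $\Sp$ by at most $(3/r)^N$ balls $B_a=B(a,r)$. We write $\lesssim$ for an inequality up to a factor $e^{C\epsilon\beta N}$. For large $\beta$, such a factor absorbs the volume and the number of the balls, as well as $\max|\nabla f|$. In particular, the density of $\mu_\beta$ with respect to $\nu$ is w.h.p.\ comparable to $e^{\beta N(f-E_0)}$ in this sense. Let $\mathcal E(\varphi)=\int|\nabla\varphi|^2d\mu_\beta$.

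By \eqref{eq:frames}, w.h.p.\ there are two orthogonal points with $f\geq E_0-\epsilon$. They lie in different components of $\{f\geq C_1\}$. Let $\varphi=\min\{1,f-C_1\}$ on one of these components, and $\varphi=0$ elsewhere. Then $\Var_{\mu_\beta}(\varphi)\gtrsim1$ and $\mathcal E(\varphi)\lesssim e^{-\beta N(E_0-C_1-1)}$. This gives the first inequality.

For the second we follow the path argument of \cite{HKS}. Let $\varphi$ be arbitrary, and let $\varphi_a$ be its $\nu$-average over $B_a$. If $B_a$ and $B_b$ intersect, the Poincar\'e inequality on the convex cap $B(a,3r)$ gives
\[
(\varphi_a-\varphi_b)^2\lesssim e^{\beta N(E_0-f(a))}\mathcal E(\varphi).
\]
It also gives $\int_{B_a}(\varphi-\varphi_a)^2d\mu_\beta\lesssim\mathcal E(\varphi)$. By \eqref{eq:radial}, any two balls $B_a$ and $B_b$ are joined by a chain of distinct intersecting balls, at whose centers $f\geq\min\{f(a),f(b),E_\infty\}-2\epsilon$. Hence
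\[
\mu_\beta(B_a)\mu_\beta(B_b)(\varphi_a-\varphi_b)^2\lesssim e^{\beta N[f(a)+f(b)-E_0-\min\{f(a),f(b),E_\infty\}]}\mathcal E(\varphi)\lesssim e^{\beta N(E_0-E_\infty)}\mathcal E(\varphi).
\]
Summing over $a$ and $b$ yields $\Var_{\mu_\beta}(\varphi)\lesssim e^{\beta N(E_0-E_\infty)}\mathcal E(\varphi)$. Since $\epsilon$ is arbitrary, the proof is complete. \qed

\section{Appendix: Gaussian estimates}

\begin{lem}\label{lem:modulus}
Fix $u\in\Sp$ and $0<r\leq R\leq2$. Then $\E\max_{B(u,r)}f_p\leq\sqrt p\,r$. Moreover, w.h.p.
\[
|f_p(x)-f_p(y)|\leq C\sqrt p\,r\sqrt{\log(3R/r)}\qquad\text{for all }x,y\in B(u,R)\text{ with }|x-y|\leq r.
\]
\end{lem}

\begin{proof}
We have $\E(f_p(x)-f_p(y))^2\leq p|x-y|^2/N$. The first claim follows by comparison with a linear field, using the Sudakov--Fernique inequality \cite{LT}. For the second, take an $r$-net of $B(u,R)$ with at most $(3R/r)^N$ points. For each point $z$ of the net, the maximum of $\pm(f_p-f_p(z))$ on $B(z,2r)$ has mean at most $2\sqrt p\,r$. Its Lipschitz constant is at most $2r\sqrt{p/N}$. Apply \eqref{eq:conc} and a union bound.
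\end{proof}

The next lemma is the estimate behind the algorithm of \cite{S21}.

\begin{lem}\label{lem:hess}
For any mixture and $\epsilon>0$ there are $\kappa,\Lambda>0$ such that w.h.p.\ the following hold for all $|x|\leq2$. The derivatives of $F$ at $x$ of order at most three have operator norm at most $\Lambda$. The matrix $\nabla^2F(x)$ has at least $\kappa N$ eigenvalues larger than $2\sqrt{\xi''(|x|^2)}-\epsilon$.
\end{lem}

\begin{proof}
A net argument shows that w.h.p.\ the Gaussian tensors defining $H_N$ have injective norm $O(\sqrt N)$. This gives the first claim. For fixed $x\neq0$, the compression of $\nabla^2F(x)$ to $x^\perp$ is $\sqrt{\xi''(|x|^2)}$ times a GOE matrix. The empirical spectral measure of a GOE matrix satisfies a large deviation principle at speed $N^2$, whose rate function vanishes only at the semicircle law \cite{BG}. So for small $\kappa$ the second claim, with $\epsilon/2$ in place of $\epsilon$, fails at $x$ with probability at most $e^{-c'N^2}$. Here $c'>0$ does not depend on $x$. Take a union bound over a net of exponential size, and extend to all $x$ using the bound on the third derivative.
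\end{proof}

\begin{lem}\label{lem:hyper}
Let $Z$ and $Z'$ be jointly Gaussian standard vectors whose cross-covariance has operator norm at most $\varrho\leq1$. If $\Phi=\Phi(Z)$ and $\Phi'=\Phi'(Z')$ are non-negative and bounded, with positive means, then
\[
\E[\Phi\Phi']\leq\E\Phi\;\E\Phi'\,\Big(\frac{\|\Phi\|_\infty\|\Phi'\|_\infty}{\E\Phi\;\E\Phi'}\Big)^{\varrho}.
\]
\end{lem}

\begin{proof}
Nelson's hypercontractivity theorem \cite{Ne}, applied to the contraction given by the cross-covariance, yields $\E[\Phi\Phi']\leq\|\Phi\|_{1+\varrho}\|\Phi'\|_{1+\varrho}$. Now use $\|\Phi\|_{1+\varrho}\leq\E\Phi\,(\|\Phi\|_\infty/\E\Phi)^{\varrho/(1+\varrho)}$, and the same bound for $\Phi'$.
\end{proof}

\end{document}
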